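\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Sing}{\mathcal{S}}
\newcommand{\Pop}{\mathcal{P}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dP}{\dim_{\mathrm{par}}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Mean convex flow with contact angle]{Partial regularity of mean convex mean curvature flow with prescribed contact angle}
\author{Claude}
\date{Autonomous unpublished manuscript}

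\begin{document}

\begin{abstract}
We prove the optimal partial regularity theorem for the weak mean curvature flow of a mean convex drop that meets the wall of a container in $\R^{n+1}$ at a prescribed angle $\theta\ne\pi/2$. If the wall is mean convex, then for all time the flow is smooth up to the contact line outside a closed set of parabolic Hausdorff dimension at most $n-1$. All tangent flows have multiplicity one, and Brakke's inequality is an equality. For a general wall, the only additional singularities are points where the interface pops against the wall. In $\R^3$, in every container, the flow is smooth at almost every time and at all large times. The main ingredient is a sheeting theorem for outward minimizing flows near double planes, films and wedges.
\end{abstract}

\maketitle

\section{Introduction}

The gradient flow of the capillary energy of a drop in a container is the mean curvature flow (MCF) with a prescribed contact angle $\theta$. A smooth solution can pinch, leave the wall or run into it, so the evolution has to be continued in a weak sense. Several weak solutions are available: viscosity solutions \cite{Barles,IS}, minimizing movements \cite{BK,EJ}, BV solutions \cite{HL}, and the Brakke flows that Tashiro \cite{Tashiro} obtained by elliptic regularization. These constructions do not tell us how large the singular set is, or whether there is still a smooth contact line after the first singular time. Regularity is left open in \cite{Tashiro}.

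We settle this question for mean convex drops, in all dimensions. In short, the result is as follows.

\begin{theorem*}
Let $M\subset\R^{n+1}$ be a smooth compact mean convex domain, and let $K_0\subset M$ be a smooth strictly mean convex drop with contact angle $\theta\in(0,\pi)\setminus\{\pi/2\}$. Then the weak MCF of $K_0$ is a classical solution, up to the wall, outside a closed subset of space-time of parabolic Hausdorff dimension at most $n-1$. Its tangent flows have multiplicity one.
\end{theorem*}

The bound is attained by singularities on the wall. Section \ref{sec:main} contains the full statement, which covers every smooth container.

For closed hypersurfaces this is White's theorem \cite{W00}; see also \cite{W03,Andrews,HK}. For $\theta=\pi/2$ it is due to Edelen, Haslhofer, Ivaki and Zhu \cite{EHIZ}, who built on \cite{Edelen}. Recent work on the right angle includes \cite{BH}. Two tools of that theory are missing at other angles. A blow-up can no longer be reflected to a flow without boundary. Also, the boundary conditions for the second fundamental form $A$ contain terms quadratic in $A$, which obstruct the maximum principle for $|A|/H$. Earlier work on the classical flow at other angles includes Freire's study of graphs \cite{Freire}. Much more is known in the stationary case. We refer to \cite{DPM,CEL} for minimizers, to \cite{DEGL} for varifolds, and to Wang and Zhang \cite{WZ} for stable hypersurfaces.

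Our proof uses neither reflection nor a bound for $|A|/H$. Its core is Theorem \ref{thm:sheeting}, a curvature estimate for outward minimizing flows that are close to a static cone with a large spine. There are three collapsed cones to consider: a double plane, a film on the wall, and a wedge that touches the wall only along its edge. The difficulty is that the nearby flow may have many tiny holes. We treat the three cones together, by an induction on the density. We follow a hole down to smaller and smaller scales on nested time intervals, and a Bernstein theorem shows that this process never stops. For a smooth flow that is absurd.

Several ideas come from earlier work. Outward minimality, the use of static limits as $t\to\infty$ together with a Bernstein theorem, and the study of the gap between two sheets are all from \cite{W00}. The tilt function and the truncation in Lemma \ref{lem:tilt} are those of Wang and Zhang \cite{WZ}, who follow Schoen and Simon \cite{SS} and Bellettini \cite{Bellettini}. We include a proof of what we need. The gradient estimate in Lemma \ref{lem:pde} uses Korevaar's method \cite{Korevaar}. We do not classify the tangent flows, and in particular we do not claim that they are convex.

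Section \ref{sec:prelim} fixes notation and states the results. Section \ref{sec:compact} treats compactness and monotonicity, and Section \ref{sec:flat} proves local regularity at the contact line. Section \ref{sec:sheeting} contains the sheeting theorem. In Section \ref{sec:elliptic} we approximate the weak flow by smooth ones and prove the main results.

\section{Preliminaries and main results}\label{sec:prelim}

\subsection{Basic notation}
Points of space-time are written $X=(x,t)$, and $P_r(X)=B_r(x)\times(t-r^2,t+r^2)$. We write $\dP$ for Hausdorff dimension in the metric $\max\{|x-x'|,|t-t'|^{1/2}\}$. A set of negative dimension is empty. Closed sets converge in the local Hausdorff sense. The ambient gradient is $D$, and $\nabla,\Delta$ act along a hypersurface.

The container $M\subset\R^{n+1}$ is a closed smooth domain. Its \emph{wall} $\partial M$ has outer normal $N$. The wall is mean convex where its mean curvature vector vanishes or points into $M$. Interiors and boundaries of subsets of $M$, or of $M\times\R$, are taken relative to these spaces. Throughout,
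\[
\theta\in(0,\pi)\setminus\{\pi/2\},\qquad a=\cos\theta,\qquad s=\sin\theta .
\]

A \emph{smooth drop} is a closed set $K\subset M$ that lies on one side of its boundary $\Sigma$, where $\Sigma$ is a smooth properly embedded hypersurface with
\[
\Gamma:=\partial\Sigma=\Sigma\cap\partial M,\qquad \nu\cdot N=a\quad\text{on }\Gamma .
\]
Here $\nu$ is the outer normal of $K$. We call $U=M\setminus K$ the \emph{void}. Thus $\theta$ is the angle of the void at the wall. The set $W=K\cap\partial M$ is \emph{wet}, and the rest of the wall is \emph{dry}. We put $A=\nabla\nu$, $H=\operatorname{tr}A$ and $\vec H=-H\nu$. The outer conormal $\eta$ of $\Sigma$ satisfies $N=a\nu+s\eta$. The capillary energy is the signed measure
\begin{equation}\label{eq:energy}
\mu_K=\Ha^n\llcorner\Sigma+a\,\Ha^n\llcorner W .
\end{equation}
It is defined in the same way for sets of finite perimeter.

\subsection{Definition of the weak flow}
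Let $\Delta_1v=|Dv|\dv(Dv/|Dv|)$, and let $M$ be compact. The problem
\begin{equation}\label{eq:levelset}
\partial_tv=\Delta_1v\quad\text{in }M,\qquad Dv\cdot N+a|Dv|=0\quad\text{on }\partial M
\end{equation}
has a unique viscosity solution for each continuous initial function, and it obeys the comparison principle \cite{Barles,IS}. Composition with a continuous nondecreasing function preserves sub- and supersolutions \cite{Giga}. Hence $K_t=\{v(\cdot,t)\ge0\}$ depends only on $K_0$. This is the \emph{level set flow} with contact angle $\theta$. Let $\K\subset M\times(0,\infty)$ be its track, $\Sigma_t$ the time slices of $\partial\K$, and $\mu_t$ the corresponding measures \eqref{eq:energy}.

\begin{definition}
A point $X\in\partial\K$ is \emph{regular} if, in some $P_r(X)$, the sets $K_t$ are smooth drops moving smoothly by mean curvature. The other points of $\partial\K$ form the closed set $\Sing$. A \emph{tangent flow} at $X$ is a limit of parabolic dilations of $\K-X$ by factors tending to $\infty$. A point $X$ on the wall is a \emph{popping point} if some tangent flow at $X$ equals the tangent plane of the wall at all negative times. The set of popping points is $\Pop\subset\Sing$.
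\end{definition}

\subsection{Main results}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $n\ge1$, let $M\subset\R^{n+1}$ be a smooth compact domain, and let $K_0$ be a smooth drop with $H>0$. Its level set flow has the following properties.
\begin{enumerate}
\item $\dP(\Sing\setminus\Pop)\le n-1$ and $\dP\Pop\le n$.
\item If the wall is mean convex near $x$, then $(x,t)\notin\Pop$ for every $t$.
\item Let $T$ be a tangent flow at $X\in\partial\K\setminus\Pop$. Then $T_t=\sqrt{-t}\,T_{-1}$ for $t<0$. Outside a closed set of dimension at most $n-3$, the rescaled interfaces at time $-1$ converge smoothly up to the wall, with multiplicity one.
\item For nonnegative $\phi\in C^1$ and almost all $0<t_1<t_2$,
\begin{equation}\label{eq:brakke}
\mu_{t_2}(\phi)-\mu_{t_1}(\phi)\le\int_{t_1}^{t_2}\Bigl(\int_{\Sigma_t}(\vec H\cdot D\phi-H^2\phi)\,d\Ha^n+\mu_t(\partial_t\phi)\Bigr)dt .
\end{equation}
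If $\Pop=\emptyset$, then equality holds for all $0<t_1<t_2$.
\end{enumerate}
\end{theorem}

Inequality \eqref{eq:brakke} is the Brakke inequality with contact angle from \cite{Tashiro}, here for measures of unit density. For closed hypersurfaces the equality is due to Metzger and Schulze \cite{MS}.

\begin{theorem}\label{thm:time}
Under the same assumptions the following hold.
\begin{enumerate}
\item Outside a closed set of dimension at most $n-3$, $\Sigma_t$ converges locally smoothly as $t\to\infty$ to a (possibly empty) union of minimal hypersurfaces, at most two through each point. Each has contact angle $\theta$ along its boundary.
\item If $n\le2$, then $\Sigma_t$ is regular everywhere for almost every $t$ and for all large $t$.
\end{enumerate}
\end{theorem}

\begin{remark}
The examples given in \cite{EHIZ} for the right angle adapt to show that both bounds in Theorem \ref{thm:main}(1) are sharp. In a ball, take a thin $O(n)$-invariant ring along the equator whose cross-section is a circular cap. It disappears in finite time, by comparison with thinner rings. At the last time when it meets the wall, it is singular along an $(n-1)$-sphere in the wall. In $M=\{1\le|x|\le3\}$, the drop $\{1\le|x|\le2\}$ pops along the whole unit sphere.
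\end{remark}

\section{Compactness for outward minimizing flows}\label{sec:compact}

In Sections \ref{sec:compact}--\ref{sec:sheeting} the ambient space is $\R^{m+1}$ with $m\ge2$. We shall apply the results with $m=n+1$. We use coordinates $x=(x_1,x',z)\in\R\times\R^{m-1}\times\R$ and put $\HH=\{z\ge0\}$.

\begin{definition}
A smooth flow of smooth drops by mean curvature in $\Omega\times I$ is \emph{admissible} if $H\ge0$ and each $K_t$ is \emph{outward minimizing}. This means that $\mu_{K_t}(\Omega')\le\mu_F(\Omega')$ whenever $K_t\subset F\subset M$ and $F\setminus K_t\Subset\Omega'\Subset\Omega$.
\end{definition}

Call a ball $B_r\subset\Omega$ \emph{nearly flat} if the wall in it is empty, or is a graph with curvature at most $c_0/r$. Here $c_0=c_0(m,a)$ is small.

\begin{lemma}\label{lem:density}
Let $K$ be a slice of an admissible flow, and let $B_{2r}(x)$ be nearly flat. Then $\Ha^m(\Sigma\cap B_r(x))\le Cr^m$. Each component of $U\cap B_r(x)$ whose closure contains $x$ has volume at least $cr^{m+1}$.
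\end{lemma}

\begin{proof}
Let $E$ be a union of components of $U\cap B_\rho(x)$, with $\rho\le r$. Let $p,q,w$ be the areas of the parts of its Euclidean boundary on $\Sigma$, on $\partial B_\rho(x)$ and on the wall. Comparison with $K\cup E$ gives $p\le q+aw$. The divergence theorem for a constant field close to $N$ gives $w\le(1+Cc_0)(p+q)$. Since $|a|<1$, we get $p+w\le Cq$. This proves the area bound. Now let $v(\rho)$ be the volume in $B_\rho(x)$ of the given component. The isoperimetric inequality gives $v^{m/(m+1)}\le Cv'$, and we integrate.
\end{proof}

For a smooth flow, the angle condition gives
\begin{align}
\frac{d}{dt}\mu_t(\phi)&=\int_{\Sigma_t}(\vec H\cdot D\phi-H^2\phi)+\mu_t(\partial_t\phi),\label{eq:evol}\\
\int\dv^\top Y\,d\mu_t&=-\int_{\Sigma_t}\vec H\cdot Y-a\int_{W_t}\vec H_{\partial M}\cdot Y+s\int_{\Gamma_t}Y\cdot N,\label{eq:var}
\end{align}
for compactly supported $\phi$ and $Y$. Take $\phi=\zeta^2$ in \eqref{eq:evol}, with $\zeta$ a cutoff. Then apply the divergence theorem on $\Sigma_t$ to $\zeta N$, for an extension of $N$. For balls $B_r$ well inside a nearly flat ball, and time intervals of length $r^2$, we obtain
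\begin{equation}\label{eq:local}
\iint_{\Sigma_t\cap B_r}H^2\le Cr^m,\qquad\int\Ha^{m-1}(\Gamma_t\cap B_r)\,dt\le Cr^{m+1}.
\end{equation}

Suppose that the flow is admissible in $P_{2R}(X_0)$ and that $B_{2R}(x_0)$ is nearly flat. Suppose also that this ball either is centred on the wall or misses it. Let $\chi$ be the square of a standard cutoff that is $1$ on $B_{R/4}(x_0)$ and is supported in $B_{R/2}(x_0)$. With $\xi=x-x_0$ and $\tau=t_0-t$, put
\[
\rho=(4\pi\tau)^{-m/2}e^{-|\xi|^2/4\tau},\qquad J=\vec H+\frac{\xi^\perp}{2\tau},\qquad\Theta(X_0,r)=\mu_{t_0-r^2}(\chi\rho).
\]

\begin{lemma}\label{lem:mono}
For $0<r_1<r_2<R/8$,
\[
\Theta(X_0,r_1)+\frac12\int_{t_0-r_2^2}^{t_0-r_1^2}\int_{\Sigma_t}\chi|J|^2\rho\le\Theta(X_0,r_2)+C\frac{r_2}{R}.
\]
\end{lemma}

\begin{proof}
Combine \eqref{eq:evol} for $\phi=f\rho$ with \eqref{eq:var} for $Y=fD\rho$. Huisken's computation \cite{Huisken} gives
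\begin{equation}\label{eq:weighted}
\frac{d}{dt}\mu_t(f\rho)=\int_{\Sigma_t}(Df\cdot J-f|J|^2)\rho+\int\Bigl(\partial_tf-\frac{\xi\cdot Df}{2\tau}\Bigr)\rho\,d\mu_t+E,
\end{equation}
where
\[
E=a\int_{W_t}\Bigl(f\vec H_{\partial M}-Df-f\frac{D^\perp\rho}{\rho}\Bigr)\cdot D^\perp\rho-s\int_{\Gamma_t}fD\rho\cdot N .
\]
If the wall has curvature at most $\kappa$, then $|D\rho\cdot N|\le C\kappa|\xi|^2\rho/\tau$ on it. Take $f=\chi$. The integral over $W_t$ is at most $CR^{-2}$ in absolute value. By \eqref{eq:local} and a covering by balls of radius $r$, the integral over $\Gamma_t$ contributes at most $Cr/R$ during $r^2\le\tau\le4r^2$. We sum over dyadic $r$. The remaining terms with $D\chi$ are handled by Young's inequality and the decay of $\rho$.
\end{proof}

\begin{definition}
Consider admissible flows in containers $M^i\to M$, converging locally smoothly, on regions that exhaust $\Omega\times I$. If their tracks $\K^i$ converge to $\K$ and $\mu^i_t\rightharpoonup\mu_t$ for all $t$, we call $(\K,\mu)$ a \emph{limit flow}. It is \emph{entire} if $\Omega\times I$ is all of space-time and $M$ is $\R^{m+1}$ or $\HH$. The \emph{centres} of an entire flow are all points if $M=\R^{m+1}$, and the points on the wall if $M=\HH$. A limit flow is \emph{static} if it is independent of time. A \emph{static cone} is a static entire limit flow that is invariant under dilations.
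\end{definition}

For entire flows we omit $\chi$ from the definition of $\Theta$. We put $\Theta_Q=(1+a)/2$, which is the density at a smooth contact point.

\begin{prop}\label{prop:limits}
\begin{enumerate}
\item Every sequence of admissible flows as above has a convergent subsequence. The same holds for sequences of limit flows, and their limits are limit flows. The tracks of $\Sigma^i_t$ converge to $\partial\K$. Away from the wall, $\mu$ is an integral Brakke flow.
\item The density $\Theta(X)=\lim_{r\to0}\Theta(X,r)$ exists. It is upper semicontinuous under convergence of flows and points, separately for points on the wall and off the wall. Off the wall $\partial\K=\{\Theta\ge1\}$, and on the wall $\partial\K=\{\Theta\ge\Theta_Q\}$. A point on the wall with $\Theta=\Theta_Q$ is a limit of contact points of the approximating flows.
\item If $X$ is a centre of an entire flow, then $\Theta(X,r)$ is nondecreasing in $r$. If it is constant, the flow is backward self-similar about $X$.
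\item If $I$ is unbounded above, the translates $(K_{t+t'},\mu_{t+t'})$ converge to a static limit flow as $t'\to\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\phi\ge0$ be $C^1$ and supported in a ball $B$. Since $\frac{d}{dt}|K_t\cap B|=-\int_{\Sigma_t\cap B}H$, formula \eqref{eq:evol} shows that $\mu_t(\phi)+\|D\phi\|_\infty|K_t\cap B|$ is nonincreasing. Together with Lemma \ref{lem:density}, Helly's theorem and a diagonal argument, this gives compactness and (4). Integrality away from the wall is Ilmanen's compactness theorem \cite{Ilmanen}. Existence and semicontinuity of $\Theta$ follow from Lemma \ref{lem:mono}.

Let $\mathcal M$ be a subsequential limit of the tracks of $\Sigma_t^i$. A small cylinder around a point outside $\mathcal M$ is eventually all drop or all void. So $\partial\K\subset\mathcal M$, and outside $\mathcal M$ the density is $0$, or $a$ at wet points. At points of $\mathcal M$ off the wall we have $\Theta\ge1$. In view of the area bounds, $\mathcal M$ is therefore Lebesgue null. For $X\in\mathcal M$, Lemma \ref{lem:density} shows that the voids fill a fixed fraction of $P_r(X)$. Hence $\mathcal M=\partial\K$.

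At a limit of contact points, $\Theta\ge\Theta_Q$. Near any other point of $\mathcal M$ on the wall, along a subsequence, $\Sigma^i_t$ has no boundary and the wall is all wet or all dry. Huisken's formula for $\Sigma^i_t$ alone then gives $\Theta\ge1+\min(a,0)$. Since $\max(a,0)<\Theta_Q<1+\min(a,0)$, this proves (2).

For (3), let $i\to\infty$ and then $R\to\infty$ in Lemma \ref{lem:mono}. If the ratio is constant, then $J\to0$ in $L^2_{\mathrm{loc}}$. Formula \eqref{eq:weighted} with $f=\phi(\xi/\sqrt\tau)$ now shows that $\mu$ is self-similar. By (2) so is $\partial\K$, and therefore so is $\K$.
\end{proof}

In particular, tangent flows of limit flows are entire limit flows and are backward self-similar. Blow-ups of static flows, and blow-downs of static entire flows, are static cones. While a limit flow is static, the volume swept out by its approximations tends to zero, so $\iint|H|\to0$ locally. By \eqref{eq:var}, the first variation along a flat wall then vanishes in the limit. We refer to this as the \emph{balance of forces}.

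Proposition \ref{prop:limits} allows us to apply White's abstract stratification theorem \cite[Section 8]{W97} to $\Theta$, once on the wall and once off it. It says the following. For a tangent flow $T$, the set of centres with $\Theta=\Theta(0)$ has one of the forms
\begin{equation}\label{eq:spine}
V\times\{0\},\qquad V\times(-\infty,t_*],\qquad V\times\R .
\end{equation}
Here $t_*\ge0$, and $V$ is a linear space, the \emph{spine}, along which $T$ is invariant for $t<0$. In the second case $T$ is static for $t<t_*$, and in the third it is a static cone. Put $d(T)=\dim V+2$ in the third case and $d(T)=\dim V$ otherwise. Then
\begin{equation}\label{eq:strat}
\dP\{X:\ d(T)\le d\text{ for every tangent flow $T$ at }X\}\le d .
\end{equation}
The description \eqref{eq:spine} holds for any entire limit flow whose Gaussian ratios at all centres are at most $\Theta(0)$.

\begin{definition}
A point $X$ of a limit flow is \emph{wild} if some sequence of admissible flows converging to this limit flow has points $X_i\to X$ with $|A|(X_i)\to\infty$. Otherwise $X$ is \emph{tame}.
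\end{definition}

Wildness is preserved by rescalings and translations. By a diagonal argument it is also preserved under limits of flows and points. So the wild set is closed, it inherits the symmetries of the flow, and every tangent flow at a wild point is wild at the origin.

A bound for $|A|$ gives bounds for all derivatives up to the contact line, by the Schauder theory for oblique problems \cite{Lieb96}. Near a tame point, the hypersurfaces $\Sigma_t^i$ therefore subconverge smoothly to finitely many oriented \emph{sheets}. Each sheet is a smooth MCF with $H\ge0$, which has contact angle $\theta$ or has no boundary. Sheets may touch, but they do not cross. By Lemma \ref{lem:density}, there is no void between two sheets that are tangent, or between the wall and a sheet tangent to it. Hence each sheet has a collar of void on the side of its normal, and no two sheets through a point have the same normal there. If limit flows converge to a flow that is tame at $X$, a diagonal argument shows that their sheets converge smoothly near $X$.

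\section{Flat cones and local regularity}\label{sec:flat}

We use five \emph{models}. Two are one-sheeted: the half-space $\{z\le0\}$ in $\R^{m+1}$, and $Q=\{sx_1\le az\}$ in $\HH$. Three are \emph{collapsed}:
\[
\text{the plane }\{z=0\}\subset\R^{m+1},\qquad\text{the film }\{z=0\}\subset\HH,\qquad\text{the wedge }\{s|x_1|\le az\}\subset\HH .
\]
The wedge is a model only if $a>0$. Its faces have normals $\nu_\pm=(\pm s,0,-a)$. A \emph{copy} of a model is its image under an isometry of the container.

\begin{lemma}\label{lem:halfspace}
Let $\sigma$ be an integral $m$-varifold supported in $\HH$, with $\sigma(B_r(x))\le Cr^m$ for all balls. Suppose that it has mean curvature $-x^\perp/2$, and no boundary, in $\R^{m+1}\setminus Z$, where $Z$ is closed and $\Ha^{m-1}(Z)=0$. Then $\sigma$ is supported in $\partial\HH$.
\end{lemma}

\begin{proof}
A cutoff argument removes $Z$. The first variation along $e^{-|x|^2/4}e_z$ then gives $\int ze^{-|x|^2/4}d\sigma=0$.
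\end{proof}

\begin{prop}\label{prop:local}
A point $X$ of a limit flow is tame if it lies off the wall and $\Theta(X)\le1$, or if it lies on the wall and $\Theta(X)\le\Theta_Q$. In particular, $X$ is tame if the sets $K_t$ agree near $X$ with a fixed copy of the half-space or of $Q$.
\end{prop}

\begin{proof}
Off the wall this is White's local regularity theorem \cite{W05}. Let $X$ be on the wall. We may assume $\Theta(X)=\Theta_Q$. Fix any approximating sequence.

\emph{Step 1: every blow-up $T$ at contact points $Y_i\to X$ and scales $r_i\to0$ is a static copy of $Q$.} By Lemma \ref{lem:mono}, all Gaussian ratios of $T$ at centres are at most $\Theta_Q$. By Proposition \ref{prop:limits}(2), the part of $\partial T$ on the wall is thus exactly the set \eqref{eq:spine}. Let $Z$ be its slice at time $-1$.

Suppose that $Z$ is empty or $\dim Z\le m-2$. By Lemma \ref{lem:halfspace} there is no mass off the wall at time $-1$. The wall minus $Z$ is connected, so it is all wet or all dry. Then $\Theta(0)\in\{0,a\}$, which is false.

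Suppose that $\dim Z=m-1$. For $t<0$ the flow is static. It consists of half-planes in $\{z>0\}$ of total integer multiplicity $l$, and of $w\in\{0,1,2\}$ wet halves of the wall. The density gives $l+aw=1+a$. Since $0<|a|<1$, we get $l=w=1$. By the balance of forces, $T_t$ is a copy of $Q$ for $t<0$. The set \eqref{eq:spine} separates the wet points from the dry points in $\partial\HH\times\R$. It must therefore be $V\times\R$, and $T$ is static for all time.

It remains to exclude $\dim Z=m$, in which case $T_{-1}$ has no mass off the wall. Take a continuous $\phi\ge0$ with compact support in $\{z>0\}$, symmetric about the $z$-axis, with $F_Q:=\int_{\partial Q}\phi>0$. Let $F_i(r)$ be the integral of $\phi$ over the interface at time $-1$ of the $i$th flow, after rescaling about $Y_i$ at scale $r$ and turning $N$ into $-e_z$. This function is continuous. It tends to $F_Q$ as $r\to0$, because the $i$th flow is smooth. If $F_i(r_i)\to0$, there are $r_i'<r_i$ with $F_i(r_i')=F_Q/2$. A blow-up at the scales $r'_i$ would then be of neither of the two possible types. This completes Step 1.

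\emph{Step 2.} Suppose that $\lambda_i=|A|(X_i)\to\infty$ with $X_i\to X$. By the usual point selection we may assume $|A|\le2\lambda_i$ on $P_{R_i/\lambda_i}(X_i)$, where $R_i\to\infty$. Let $Y_i$ be a contact point nearest to $X_i$ in space-time, at distance $d_i$. Then $d_i\to0$ by Proposition \ref{prop:limits}(2).

If $\lambda_id_i$ is bounded, blow up about $Y_i$ at scale $1/\lambda_i$. The convergence is smooth, and the limit has $|A|=1$ somewhere. This contradicts Step 1. If $\lambda_id_i\to\infty$, blow up at scale $d_i$. The points $X_i$ tend to a point of $\partial Q\times\R$ that is not a limit of contact points. It therefore lies off the wall and has density one. So it is tame, which contradicts $\lambda_id_i\to\infty$.

For the last statement, compare $K^i_t$ with its union with a thin cylinder over a disc in the flat face. This shows that the face has multiplicity at most one. The edge of $Q$ carries no mass, by Lemma \ref{lem:density}. The required density bounds follow.
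\end{proof}

\begin{lemma}\label{lem:cones}
Let $T$ be a static cone with $\partial T\ne\emptyset$ whose spine $V$ has dimension at least $m-2$. If $T$ is tame outside $V$, then as a set it is a copy of a model.
\end{lemma}

\begin{proof}
This is clear if $\dim V=m$. Otherwise there is at least one sheet, by Proposition \ref{prop:limits}(2).

Suppose that $\dim V=m-2$. The link of the cross-section consists of geodesics. Each continues to a great circle, or to half of one with its ends on the wall. Two distinct such curves cross unless they are half circles with the same ends. So $T$ is invariant in a further direction, which is impossible.

Suppose that $\dim V=m-1$. In the cross-section the void is a finite union of sectors. Each side of a sector is a sheet or a dry half of the wall, and each sheet is a side of one sector. We claim that a sector between two sheets has angle at least $\pi$, and that a sector between a sheet and the dry wall has angle $\alpha\ge\theta$.

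If not, filling a triangle at the tip lowers the energy of the cross-section. In the first case this is the triangle inequality. In the second, cut off unit length of the sheet by a segment that meets the wall at angle $\theta$. The energy changes by $\cos(\theta-\alpha)-1<0$. Now add to $K^i_0$ the product of a ball of radius $R$ in $V$ with the union of the triangle and a disc of radius $\delta$ at the tip. In the limit the energy changes by at most $(-c+C\delta)R^{m-1}+CR^{m-2}$. This contradicts outward minimality for small $\delta$ and large $R$, and the claim follows.

If $M=\R^{m+1}$, the claim and the balance of forces leave only the half-space and the plane. Let $M=\HH$. Since $T$ is not the film, every sector is adjacent to the dry wall. A sector of angle $\alpha$ exerts the horizontal force $\pm(\cos\alpha-a)$. If there is one sector, then $\alpha=\theta$ and $T$ is a copy of $Q$. If there are two, they have the same angle $\alpha\in[\theta,\pi/2]$, so $a>0$.

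Suppose in this last case that $\alpha>\theta$. Take $V$ to be the $x'$-space, and choose $\alpha'\in(\theta,\alpha)$. For small $\delta>0$ the function
\[
\psi=x_1\sin\alpha'-z\cos\alpha'+x_1^2+z^2-\delta|x'|^2-t^2
\]
has a strict local maximum on $T\times\R$ at the origin. So it has local maxima on $\K^i$ at points $X_i\to0$. If $X_i$ were on the wall, $D\psi$ would be a nonnegative combination of $\nu$ and $N$, or a nonnegative multiple of $N$. Then $D\psi\cdot N\ge a|D\psi|$, contrary to $\cos\alpha'<a$. So $X_i$ lies on $\Sigma^i_t$ away from the wall, and $(\frac{d}{dt}-\Delta)\psi\ge0$ there. But this quantity tends to $-2+2(m-1)\delta<0$. Hence $\alpha=\theta$, and $T$ is the wedge.
\end{proof}

At a tame point of $\partial\K$ the tangent flow is a union of planes and half-planes that do not cross. By Lemma \ref{lem:cones} it is a copy of a model. There are two sheets through the point for the plane and the wedge, and one for the other models.

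\section{The sheeting theorem}\label{sec:sheeting}

\begin{theorem}\label{thm:sheeting}
Every static cone whose spine has dimension at least $m-2$ is tame.
\end{theorem}

We prove this first for $M=\R^{m+1}$ and then for $M=\HH$. The two proofs are written together, and in the second we use the result of the first.

\subsection{A counterexample of least density}
Suppose that the theorem fails. A cone that is wild somewhere is wild at the origin. By compactness there is a counterexample $C$ whose density $\Theta_*$ at the origin is least. Let $\mathcal C$ be the class of nonempty static entire limit flows in $M$ whose Gaussian ratios at all centres are at most $\Theta_*$. We regard them as subsets of $M$. We call $K\in\mathcal C$ \emph{almost smooth} if its wild set has dimension at most $m-3$.

\begin{lemma}\label{lem:dichotomy}
Each $K\in\mathcal C$ is almost smooth or is a copy of a collapsed model. The cone $C$ is a copy of a collapsed model.
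\end{lemma}

\begin{proof}
Suppose that a wild point $x$ of $K$ has a tangent cone $T$ with spine of dimension at least $m-2$. If $M=\HH$, then $x$ is on the wall by the first case of the theorem. Since $T$ is wild, $\Theta(x)\ge\Theta_*$. Hence $K=x+T$ by Proposition \ref{prop:limits}(3). Outside the spine of $T$, centres have density less than $\Theta_*$, and all tangent cones have spines of dimension at least $m-1$. So $T$ is tame there. By Lemma \ref{lem:cones} and Proposition \ref{prop:local}, it is a collapsed model. This applies in particular to $K=C$ and $x=0$. If there is no such $x$, then $K$ is almost smooth by \eqref{eq:strat}.
\end{proof}

We put $C$ in standard position.

\subsection{A Bernstein theorem}
Let $K\in\mathcal C$ be almost smooth. Its sheets form an oriented immersed minimal hypersurface $S$ with contact angle $\theta$. Put $L=\Delta+|A|^2$. Put $b=1+a\nu_z$ if $M=\HH$, and $b=1$ otherwise. Then $L\nu=0$ and $Lb=|A|^2$. On $\partial S$ the conormal is a principal direction. So $b$ and the horizontal components of $\nu$ satisfy
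\begin{equation}\label{eq:robin}
\partial_\eta f=qf,\qquad q=-\frac as A(\eta,\eta).
\end{equation}
A small deformation of $S$ into the void, with compact support, can be applied to the approximating drops, and there it cannot lower the energy. The second variation formula \cite{RS} gives
\begin{equation}\label{eq:stable}
\int_S|\nabla\phi|^2-|A|^2\phi^2\ge\int_{\partial S}q\phi^2
\end{equation}
for Lipschitz $\phi\ge0$ with compact support in $S$. By the area bounds, the wild set can be cut off with arbitrarily small Dirichlet energy.

Define the \emph{tilt} $g=|G|$ by
\[
G=(\nu_1,\nu')\ \text{ if $C$ is the plane or the film},\qquad G=\bigl(\nu',\sqrt k\,(\nu_z+a)\bigr)\ \text{ if $C$ is the wedge}.
\]
Here $k\in(0,1)$ is a small constant. The tilt vanishes exactly when $\nu=\pm e_z$, respectively $\nu=\nu_\pm$. Since $\nu_z+a=0$ on $\partial S$, it satisfies \eqref{eq:robin} where it is positive. Put $h=g/b$.

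\begin{lemma}\label{lem:tilt}
There are $k,\ell_0,c>0$, depending only on $m$ and $a$, with the following properties.
\begin{enumerate}
\item If $0<\ell\le\ell_0$ and $\int_{S\cap B_1}g^2\le c\ell^2$, then $h\le\ell$ on $S\cap B_{1/2}$.
\item If $K$ is a cone and $h\le\ell_0$ on $S$, then $A=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:schoen}
Lg\ge2\ell_0|A|^2\quad\text{on }\{g>0\}
\end{equation}
for some $\ell_0>0$. At a given point, $gLg=G\cdot LG+\sum_e|\nabla(e\cdot G)|^2$, where $e$ runs through an orthonormal basis of $G^\perp\subset\R^m$. For the plane and the film, $LG=0$ and the sum is $\sum|Ae|^2$ over $m-1$ orthonormal tangent vectors. This is at least $|A|^2/m$, because $A$ is trace free.

For the wedge, rotate so that $\nu'=pe_2$, and put $w=\nu_z+a$. The vectors $e_3,\dots,e_m$ are tangent. Put $B^2=\sum_{j=3}^m|Ae_j|^2$. The remaining term of the sum is $|A\hat e^\top|^2$, with $\hat e=\sqrt k\,(we_2-pe_z)/g$. We have
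\[
|\hat e^\top|^2=k\,\frac{w^2+s^2p^2}{p^2+kw^2}\ge ks^2,\qquad G\cdot LG=kaw|A|^2\ge-ka(1-a)|A|^2 .
\]
The unit vector $\tau=\hat e^\top/|\hat e^\top|$ is orthogonal to $e_3,\dots,e_m$. As $A$ is symmetric and trace free, $|A|^2\le(2+\delta)|A\tau|^2+C_\delta B^2$ for every $\delta>0$. Choose $\delta$ with $(2+\delta)a<1+a$, so that $(2+\delta)a(1-a)<s^2$. Then choose $k$ with $kC_\delta<1$. We obtain $gLg\ge c(|A\tau|^2+B^2)\ge c'|A|^2$. Since $g$ is bounded, \eqref{eq:schoen} follows.

Let $v=(h-\ell)_+$ with $0<\ell\le\ell_0$, and let $\zeta$ be a cutoff. Put $\phi=(g-\ell b)_+\zeta$ in \eqref{eq:stable}. The boundary terms cancel by \eqref{eq:robin}, and $L(g-\ell b)\ge\ell_0|A|^2$. Therefore
\begin{equation}\label{eq:Abound}
\ell_0\int bv|A|^2\zeta^2\le\int b^2v^2|\nabla\zeta|^2 .
\end{equation}
Where $h>0$ we have $\partial_\eta h=0$ and $\dv(b^2\nabla h)=bLg-g|A|^2\ge b(2\ell_0-h)|A|^2$. Testing with $v\zeta^2$ gives
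\begin{equation}\label{eq:test}
\int b^2|\nabla v|^2\zeta^2+\int b(2\ell_0-h)v|A|^2\zeta^2\le-2\int b^2v\zeta\,\nabla v\cdot\nabla\zeta .
\end{equation}
Since $h$ is bounded, \eqref{eq:Abound} and \eqref{eq:test} imply $\int|\nabla v|^2\zeta^2\le C\int v^2|\nabla\zeta|^2$. These inequalities extend to cutoffs that do not vanish on the wild set.

The divergence theorem for $\phi e_z$ gives $s\int_{\partial S}|\phi|\le\int_S|\nabla\phi|$. So the Sobolev inequality of \cite{Allard} holds on $S$ without a boundary term. De Giorgi's iteration with levels increasing from $\ell/2$ to $\ell$ now proves (1).

In (2), take $\zeta$ radial. The right side of \eqref{eq:test} vanishes, so $A=0$ on $\{h>\ell\}$ for every $\ell>0$. On $\{h=0\}$ the normal takes only two values, so $A=0$ almost everywhere there too.
\end{proof}

\begin{lemma}\label{lem:excess}
If almost smooth $K_j\in\mathcal C$ converge to a nonempty static cone $T\subset C$, then $\int_{S_j\cap B_1}g^2\to0$.
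\end{lemma}

\begin{proof}
For the plane and the film, $g=|\nabla z|$. The function $z$ is harmonic and vanishes on $\partial S_j$. Hence $\int g^2\zeta^2\le4\int z^2|\nabla\zeta|^2\to0$.

For the wedge we show that $T=C$. This is clear if $T$ is a collapsed model, so let $T$ be almost smooth. It has a sheet, by Proposition \ref{prop:limits}(2). By Lemma \ref{lem:halfspace}, every component of its hypersurface $S$ has a boundary. This boundary lies in the spine of $C$, so the normal there is $\nu_+$ or $\nu_-$, say $\nu_+$. The harmonic function $\nu_+\cdot x$ is nonpositive on $S$, and it vanishes with its gradient at the boundary point. By Hopf's lemma, the component lies in a face of $C$. The wild set does not disconnect the face, so the component fills it. As $T$ has no open wet set, the tangent cone at a tame boundary point is the wedge and not $Q$. So both faces occur, and $T=C$.

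By Proposition \ref{prop:local} the convergence is smooth away from the spine, and $g\to0$ there. The area near the spine is uniformly small.
\end{proof}

For $\beta\ge0$, the \emph{thickening} $C_\beta$ is $\{|z|\le\beta\}\cap M$ for the plane and the film, and $\{s|x_1|\le az+\beta\}\cap\HH$ for the wedge.

\begin{prop}\label{prop:bernstein}
There is $\eps_0>0$ with the following property. Suppose that $K\in\mathcal C$ has a tangent cone at infinity $T$ such that $T\cap B_1$ lies within distance $\eps_0$ of a rotated copy of $C$. Then $K$ is a copy of $C_\beta$ for some $\beta\ge0$.
\end{prop}

\begin{proof}
We first show that $T$ is a copy of a model. By Lemma \ref{lem:dichotomy} we may assume that $T$ is almost smooth, and after a rotation it is $\eps_0$-close to $C$. For small $\eps_0$, compactness and Lemma \ref{lem:excess} make $\int_{B_1}g^2$ small. Lemma \ref{lem:tilt} gives first $h\le\ell_0$ and then $A=0$. The wild set is too small to disconnect a plane or to hide a crossing. So the sheets of $T$ are whole planes and half-planes through the origin that do not cross. Thus $T$ is invariant along a space of dimension $m-1$. Its wild set has the same invariance and must be empty. Lemma \ref{lem:cones} now applies.

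For small $\eps_0$ the model can only be $C$. Rotate so that $T=C$. If $K$ is a copy of a collapsed model, we are done. Otherwise apply Lemmas \ref{lem:excess} and \ref{lem:tilt}(1) to the blow-downs of $K$. They give $g=0$ on $S$. So $S$ consists of planes parallel to $C$, or of half-planes with normals $\nu_\pm$. As before, the wild set is empty.

In the planar cases, Lemma \ref{lem:density} on a large ball excludes a layer of void between two planes or next to the wall. Hence $K$ is a slab. In the case of the wedge, the normals $\nu_+$ and $\nu_-$ alternate along the $x_1$-axis. A half-plane with normal $\nu_+$ would cross any half-plane with normal $\nu_-$ to its right. So there is just one of each, and $K$ is a copy of $C_\beta$.
\end{proof}

\subsection{Absence of holes}
Since $C$ is wild, there are admissible flows $K^i_t$ converging to $C$, and points $X_i\to0$ with $|A|(X_i)\to\infty$. If $M=\HH$, we may assume that $0\in\partial M^i$ and $N(0)=-e_z$.

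For the plane and the wedge, $M\setminus C$ has two convex components, which we call its \emph{sides}. Fix points $v_\pm$ of norm $1/2$, off the wall, one in each side. Fix $\eps<\eps_0/10$, small in terms of $a$ and $v_\pm$.

A \emph{frame} of scale $r$ at $y$ is a map $F(x)=y+rOx$ with $O$ orthogonal. If $M=\HH$, we require $y\in\partial M^i$ and $Oe_z=-N(y)$. A drop $K$ is \emph{thin} in the frame if $F^{-1}(K)\cap B_{1/\eps}$ lies within distance $\eps$ of $C$. It has a \emph{hole} in the frame if
\begin{itemize}
\item for the film: $B_r(y)$ contains a dry point;
\item for the plane and the wedge: $F(v_+)$ and $F(v_-)$ are joined by a path in $U\cap B_r(y)$.
\end{itemize}
Both properties persist at later times, since the drops shrink.

\begin{prop}\label{prop:holes}
For large $i$, the drop $K^i_1$ has no hole in the identity frame.
\end{prop}

\begin{proof}
Suppose that it has a hole along a subsequence. Choose $\Lambda_i\to\infty$ so slowly that the flows still converge to $C$ after arbitrary time shifts in $[0,2\Lambda_i]$. A \emph{chain} for the $i$th flow is a sequence of frames $F_j$ of scale $r_j=2^{-j}$ at points $y_j$, together with times $t_j$, such that:
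\begin{enumerate}
\item $F_0$ is the identity, $t_0=1$, and $|y_{j+1}-y_j|\le2r_j$;
\item the intervals $[t_j,t_j+\Lambda_ir_j^2]$ are nested;
\item at time $t_j$ the drop is thin and has a hole in $F_j$;
\item at time $t_j+\Lambda_ir_j^2$ the drop meets $\overline B_{r_j}(y_j)$.
\end{enumerate}
For large $i$, the pair $(F_0,t_0)$ alone is a chain. No chain is infinite. Indeed, the $i$th flow is smooth, so the sets $F_j^{-1}(K_{t_j})$ would subconverge to all of $M$, to a half-space or to a copy of $Q$. The limit would meet $\overline B_1$, and no such set is thin.

For each $i$, take a chain that cannot be prolonged, with last index $k_i$. Rescale so that its last frame is the identity and its last interval is $[0,\Lambda_i]$. By Proposition \ref{prop:limits}(1),(4) and a diagonal argument, there are times
\[
t_i'\in[0,\Lambda_i/4],\qquad t_i''\in[\Lambda_i/2,\Lambda_i]
\]
such that the flows recentred at these times subconverge to static flows $K'\supset K''$. Both meet $\overline B_1$, by (4). Both belong to $\mathcal C$, by Lemma \ref{lem:mono} and the choice of $\Lambda_i$.

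We claim that both are copies of thickenings of $C$. If $k_i$ is bounded, they are copies of $C$. Otherwise we use (3) at the indices $k_i-l$. The corresponding points lie within $4\cdot2^l$ of the origin. So for $R=2^l/(2\eps)$, the set $K'\cap B_R$ lies within $10\eps R$ of a rotated copy of $C$. The claim follows from Proposition \ref{prop:bernstein}.

Thus $K'$ is a thickening of a copy $C'$ of $C$. It meets $\overline B_1$ and is thin in the identity frame. So $C'$ is $O(\eps)$-close to $C$ in $B_2$, and for the plane and the wedge it separates $v_+$ from $v_-$. If the thickening had $\beta>0$, then $K^i_{t_i'}$ would contain a neighbourhood of $C'\cap B_2$ in $M^i$, by Proposition \ref{prop:limits}(1). There would be no hole. Hence $K'=C'$. The only copy of a thickening inside $C'$ is $C'$ itself, so $K''=C'$ too.

We now prolong the chain. For the film, let $y$ be a dry point in $B_1$. In the other cases, consider a path from $v_+$ to $v_-$ in the void of $K^i_{t_i'}$ in $B_1$, and fix a small $\delta>0$. By Lemma \ref{lem:density}, each point $x$ of the path is joined within $U\cap B_\delta(x)$ to a point at distance greater than $c$ from $C'$ and from the wall. Here $c>0$ does not depend on $i$. For each side of $C'$, the points $x$ that can reach that side in this way form a nonempty open subset of the path. So some $x$ can reach both sides. This $x$ is within $O(\delta)$ of the spine of $C'$. Let $y$ be the nearest point of the spine, projected to $\partial M^i$ in the case of the wedge.

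Take a frame $F$ of scale $1/2$ at $y$ with $F(C)\to C'$. At time $t_i'$ the drop is thin in $F$, because $K'=C'$. It also has a hole in $F$. For the film this is the choice of $y$. In the other cases, the two points reached from $x$ are joined to $F(v_\pm)$ by segments in $B_{1/2}(y)$ that stay away from $C'$ and the wall. Finally, $K''=C'$ and $t_i'+\Lambda_i/4\le t_i''$. So at time $t'_i+\Lambda_i/4$ the drop still meets $B_{1/2}(y)$. We have prolonged the chain, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sheeting}]
If $C$ is the film, the wall is wet in $B_1$ at all times $t\le1$. Then $K^i_t\cup(B_1\setminus M^i)$ is an admissible flow without a wall, and it converges to a half-space. By Proposition \ref{prop:local}, $|A|(X_i)$ is bounded.

In the other cases, $v_\pm$ lie in different components $E_\pm$ of $U^i_1\cap B_1$. By Lemma \ref{lem:density}, no other component meets $B_{1/2}$ for large $i$. For $t<1$, the sets $M^i\setminus(U^i_t\cap E_\pm)$ form two admissible flows in $B_{1/2}$. Their interfaces together make up $\Sigma^i_t$. Each flow converges to a half-space or to a copy of $Q$. Again $|A|(X_i)$ is bounded by Proposition \ref{prop:local}. In every case this contradicts the choice of $X_i$.
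\end{proof}

\begin{corollary}\label{cor:wild}
In a limit flow the wild set has $\dP\le m$. The wild points at which no tangent flow has an $m$-dimensional spine form a set with $\dP\le m-1$. The wild set of a slice of a static flow, or of the slice at time $-1$ of a tangent flow, has dimension at most $m-3$.
\end{corollary}

\begin{proof}
At a wild point, a tangent flow that is a static cone has $d(T)\le m-1$, by Theorem \ref{thm:sheeting}. The first two statements follow from \eqref{eq:strat}. In a static flow all tangent flows are static cones. The same holds at negative times in a tangent flow, since the density is constant along the curves $(\sqrt{-t}\,x,t)$. In both cases the wild set has $\dP\le m-1$ there, and it is locally bi-Lipschitz to the product of a slice with a time interval.
\end{proof}

\section{Elliptic regularization and proofs of the main results}\label{sec:elliptic}

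\subsection{Construction of smooth approximations}
Let $M$ and $K_0$ be as in Theorem \ref{thm:main}. The usual regularization \cite{Ilmanen,EHIZ} leads to a mixed boundary value problem on $K_0$. We avoid its corner by solving a penalized obstacle problem on all of $M$.

Let $d\ge0$ be smooth on $M$, with $|Dd|\le1$, and equal to the distance from the wall near the wall. Extend $N$ by $N=-Dd$. Choose a smooth $v_0$ with $\{v_0\ge0\}=K_0$ and $\{v_0=0\}=\Sigma_0$, such that on a collar $\{|v_0|\le\delta_0\}$
\begin{equation}\label{eq:collar}
Dv_0\ne0,\qquad-\Delta_1v_0\ge c_1>0,\qquad Dv_0\cdot N+a|Dv_0|=0\ \text{ on the wall}.
\end{equation}
To find it, start with any defining function $\tilde v$. The function $D\tilde v\cdot N+\frac as|D^\top\tilde v|$ on the wall vanishes on $\Gamma_0$. Near $\Gamma_0$ it therefore equals $\gamma\tilde v$ for a smooth $\gamma$. Extend $\gamma$ with $\gamma d>-1/2$, and take $v_0=(1+\gamma d)\tilde v$.

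Fix $T_0>0$. Put $\lambda=\max\{T_0/\delta_0,2/c_1\}$ and $G=\min\{T_0,2\lambda(v_0)_+\}$. Take smooth $G_\eps\ge0$ with
\[
|G_\eps-G|\le C\eps,\qquad|DG_\eps|\le C,\qquad|D^2G_\eps|\le C/\eps .
\]
Let $\varphi$ be smooth and nondecreasing, with $\varphi(r)=r$ for $r\le1/2$ and $\varphi(r)=1$ for $r\ge1$. Put $\Phi(r)=\varphi(r/\eps^2)$ and $f=(\eps^2+|Du|^2)^{-1/2}$. We consider
\begin{equation}\label{eq:reg}
-\dv(fDu)=f\,\Phi(G_\eps-u)\quad\text{in }M,\qquad-fDu\cdot N=a\quad\text{on }\partial M .
\end{equation}

\begin{lemma}\label{lem:pde}
For small $\eps$, problem \eqref{eq:reg} has a smooth solution $u_\eps$ with $-C\eps\le u_\eps\le G+C\eps$ and $|Du_\eps|\le C$. The constant does not depend on $\eps$.
\end{lemma}

\begin{proof}
We first prove the estimates for a smooth solution $u$. The expression $p\cdot N+a\sqrt{\eps^2+|p|^2}$ is increasing in $p\cdot N$. So, for a large fixed $\Lambda_0$, the maximum of $u-G_\eps+\Lambda_0\eps\tanh(d/\eps)$ is not on the wall. At this maximum $\Phi\ge-C/\eps$, which gives the upper bound. Likewise the minimum of $u-\Lambda_0\eps d$ is not on the wall. There $\Phi\le C\eps$, which gives the lower bound.

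For the gradient we work on the graph $\{y=u(x)/\eps\}\subset M\times\R$. It has normal $\nu=f\,(-Du,\eps)$, so $f=\nu_y/\eps$. Its mean curvature is $\Phi f$, and $\nu\cdot N=a$ on its boundary. Put $\mathcal L=\Delta-\eps^{-1}\Phi\,\nabla y\cdot\nabla$. Then
\[
\mathcal L\nu=-|A|^2\nu+f\nabla\Phi,\qquad\mathcal Lu=-\Phi,\qquad\mathcal L\psi=\operatorname{tr}^\top D^2\psi\quad\text{for }\psi=\psi(x).
\]
Also $|\nabla\Phi|\le C\Phi'$ and $\eps^{-1}\nabla\Phi\cdot e_y=-\Phi'(1-\nu_y^2+fDG_\eps\cdot\nu)$. Put $b=1-a\nu\cdot N$. Where $f$ is less than a small constant, we get
\[
\mathcal Lf\le-\bigl(|A|^2+\tfrac12\Phi'\bigr)f,\qquad\mathcal Lb\ge-|A|^2b+\tfrac12|A|^2-C-Cf\Phi' .
\]
Consider $P=\log(b/f)+\psi$, where $\psi=\Lambda_1d-\Lambda_2u$ and $\Lambda_2\eps\le1$.

On the boundary $\eta_y=-\frac as\nu_y$. The vector $\tau=e_y-\nu_y\nu-\eta_y\eta$ is tangent to the boundary. Differentiating the angle condition along it gives $sA(\eta,\tau)=-\nu\cdot D_\tau N=O(\nu_y)$. It follows that $\partial_\eta\log f$ and $\partial_\eta\log b$ both equal $-\frac asA(\eta,\eta)+O(1)$. Thus $\partial_\eta P\le C-s\Lambda_1<0$ for large $\Lambda_1$, and the maximum of $P$ is interior.

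At the maximum $\nabla\log f=\nabla\log b+\nabla\psi$. Moreover $|\nabla\log b|\le C(1+|A|)$ and $|\nabla\psi|\le\Lambda_1+1$. If $f$ is small there, then
\[
0\ge\mathcal LP=\frac{\mathcal Lb}{b}-\frac{\mathcal Lf}{f}+2\nabla\log b\cdot\nabla\psi+|\nabla\psi|^2+\mathcal L\psi\ge\tfrac14\Phi'+\Lambda_2\Phi-C_1,
\]
with $C_1$ independent of $\Lambda_2$. Take $\Lambda_2=4C_1$. If $\Phi\ge1/2$, the right side is positive. If $\Phi<1/2$, then $\Phi'=\eps^{-2}$ and $\Phi\ge-C/\eps$, so it is positive for small $\eps$. Hence $f\ge c$ at the maximum of $P$, and so $f\ge c'$ everywhere.

These estimates are uniform when $(a,G_\eps)$ is replaced by $(\sigma a,\sigma G_\eps)$ with $0\le\sigma\le1$. For $\sigma=0$ the function $0$ is a solution. The linearized problem is invertible, since $\Phi'\ge0$ and $\Phi'>0$ at the minimum point used above. The continuity method and the regularity theory for conormal problems \cite{Lieb13} give the solution.
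\end{proof}

\begin{prop}\label{prop:product}
The sets $K_t\times\R$, $t>0$, are the slices of a limit flow $\hat\K$ in the region $\{v_0>0\}\times\R$ of the container $M\times\R$. If $(x,t)\in\partial\K$ and $((x,y),t)$ is tame for some $y$, then $(x,t)$ is regular.
\end{prop}

\begin{proof}
Let $u$ be a uniform subsequential limit of $u_\eps$. Then $0\le u\le G$. Since $\Phi\le1$, $u$ is a viscosity subsolution of $-\Delta_1u=1$ with the boundary condition in \eqref{eq:levelset}. It is a solution on $\{u<G\}$, because $\Phi=1$ on compact subsets of this set for small $\eps$.

By \eqref{eq:collar}, $\lambda v_0-\delta d$ is a strict classical supersolution on $\{0\le v_0\le\delta_0\}$ for small $\delta>0$. So $u\le\lambda v_0$ there. Consequently
\begin{equation}\label{eq:free}
\{v_0>0\}\cap\{u<T_0\}\subset\{u<G\}.
\end{equation}
Let $\bar u=u$ on $K_0$ and $\bar u=\lambda v_0$ elsewhere. A test function that touches $\bar u$ from below on $\Sigma_0$ also touches $\lambda v_0$ from below. So $\bar u$ is a supersolution on $\{-\lambda\delta_0<\bar u<T_0\}$.

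Let $v$ solve \eqref{eq:levelset} with initial value $\bar u$. For small $\delta>0$, truncate $v$ and $\bar u-t$ to $[-\delta,\delta]$ and compare them. This gives $K_t\subset\{\bar u\ge t\}$ for $t<T_0-\delta$. Comparing $(u-t)_+$ with $v_+$ gives $\{u>t\}\subset K_t$. Since $\K$ is closed, $K_t=\{u\ge t\}$ for $0<t<T_0$.

The drops $K^\eps_t=\{(x,y):t+\eps y\le u_\eps(x)\}$ therefore have tracks converging to that of $K_t\times\R$. Fix a compact subset of $\{v_0>0\}\times\R\times(0,T_0)$. By \eqref{eq:free}, $\Phi=1$ on the closure of the void there, for small $\eps$. So the drops move by mean curvature, with $H=f\ge c$. The unit field $\nu(x)$ has positive divergence in the void and satisfies $\nu\cdot N=a$ on the wall. The divergence theorem on $F\setminus K^\eps_t$ shows that $K^\eps_t$ is outward minimizing. A diagonal sequence with $T_0\to\infty$ gives $\hat\K$.

At a tame point, every sheet moves into the drop with positive speed. If the tangent flow were the plane or the wedge, the two sheets would pass through each other. If it were the film, the sheet would leave the container. So it is the half-space or $Q$, and the point is regular.
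\end{proof}

From now on $m=n+1$.

\subsection{Multiplicity one}
Let $T$ be a tangent flow of $\hat\K$. Let $S_T$ be the set of tame points of $T_{-1}$ at which the tangent flow is a copy of the plane or of the film. Near such a point, the two sheets, or the sheet and the wall, are ordered solutions of the shrinker equation. They coincide by the strong maximum principle. Two coinciding sheets have opposite normals and $H\ge0$, so in both cases $H=0$.

Thus $S_T$ is a smooth minimal hypersurface without boundary on which $x^\perp=0$. It is closed in the complement of the wild set, which has dimension at most $m-3$. So the closure of each component is a stationary cone.

\begin{prop}\label{prop:mult}
Let $X_0$ be a point of $\partial\hat\K$. Suppose that $x_0$ is off the wall, or that the wall is mean convex near $x_0$. Then $S_T=\emptyset$ for every tangent flow $T$ at $X_0$.
\end{prop}

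\begin{proof}
Call a point $X$ on a sheet \emph{$\varrho$-good} if $P_\varrho(X)$ is tame, contains no contact point, and $|A|\le1/\varrho$ in it.

There is $\varrho>0$ such that, for all tangent flows $T$ at $X_0$, each component of $S_T$ contains a $3\varrho$-good point in $B_{1/2}$. To see this, consider a convergent sequence of tangent flows and a component for each. The components have area at least $c$ in $B_{1/2}$, by the monotonicity formula. By Lemma \ref{lem:density}, they have little area near the wild set of the limit $T$. So they contain points converging to a tame point of $T$. That point lies in $S_T$, and the convergence near it is smooth. This proves the assertion.

At a regular point $(x,t)$ of $\hat\K$ off the wall, let $\vartheta(x,t)>0$ be the length of the longest segment in the drop that starts at $x$ in the direction $-\nu$. Put
\[
\delta(r)=\min\Bigl\{1,\ \inf\bigl\{\vartheta(x,t_0-r^2)/r:\ x\in B_r(x_0),\ (x,t_0-r^2)\text{ is $\varrho r$-good}\bigr\}\Bigr\}.
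\]
Fix a small $r_0$. Tame points of $\hat\K$ are regular, so $\delta$ has a positive lower bound on compact subsets of $(0,r_0]$.

Suppose that some $S_T$ is nonempty. Then $\liminf_{r\to0}\delta(r)=0$. We can therefore choose $r_i\to0$ with
\begin{equation}\label{eq:minscale}
\delta_i:=\delta(r_i)\to0,\qquad\delta(r)\ge\delta_i/2\quad\text{for }r_i\le r\le r_0 .
\end{equation}
Let $T$ now be a tangent flow along $r_i$. Choose good points at which $\vartheta\le2\delta_ir_i$. After rescaling, they subconverge to a point $p$ at time $-1$. Near this point $T$ is a finite union of smooth flows without boundary that do not cross. By Theorem \ref{thm:sheeting} the point is tame. Since $\delta_i\to0$, we have $p\in S_T$. Let $S'$ be the component containing $p$, and let $q\in S'\cap B_{1/2}$ be $3\varrho$-good.

Put $L'=\Delta-\frac12x\cdot\nabla+|A|^2+\frac12$ on $S'$. The constant function $1$ can be approximated in the Gaussian $W^{1,2}$ norm by functions with compact support in $S'$. So there is a connected smooth domain $E\Subset S'$, containing $p$ and $q$, on which the top Dirichlet eigenvalue of $L'$ is positive. Fix a bump function $0\le\omega_0\le1$, not identically zero, supported very near $q$. Let $\omega$ solve $\partial_\sigma\omega=L'\omega$ on $E$, with initial value $\omega_0$ and zero boundary values. Then $\omega(p,\sigma)\to\infty$. Fix $\sigma_0$ with $\omega(p,\sigma_0)>20$.

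Write the flows rescaled by $r_i$ in the variables $x/\sqrt{-t}$ and $\sigma=-\log(-t)$. For $-\sigma_0\le\sigma\le0$ and large $i$, the two sheets, or the sheet and the wall, are locally normal graphs over $\overline E$. The graph functions tend smoothly to zero. Their difference $w_i>0$ is well defined on $\overline E$, and it equals $(1+o(1))\vartheta/r$, where $r=r_ie^{-\sigma/2}$.

Subtracting the two equations gives $\partial_\sigma w_i\ge L_iw_i$, for linear operators $L_i$ whose coefficients tend to those of $L'$. For two sheets this is an equality. For a sheet and the wall it holds because a static mean convex wall, viewed as a graph in the inward direction, is a subsolution of the flow.

By \eqref{eq:minscale} and the choice of $q$, we have $w_i(\cdot,-\sigma_0)\ge\frac14\delta_i\omega_0$. The maximum principle gives $w_i(\cdot,0)\ge\frac14\delta_i(\omega(\cdot,\sigma_0)-o(1))$. So $w_i(\cdot,0)\ge4\delta_i$ near $p$. This contradicts the choice of the points converging to $p$.
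\end{proof}

\subsection{Size of the singular set}

\begin{proof}[Proof of Theorem \ref{thm:main}]
At negative times the film is tame, by Theorem \ref{thm:sheeting}. So (2) follows from Proposition \ref{prop:mult}.

Next let $T$ be a tangent flow of $\hat\K$ at any point of the wall, with $S_T\ne\emptyset$. By Lemma \ref{lem:halfspace}, $S_T$ lies in the wall, so it is the whole wall outside the wild set. No sheet can then have a boundary. By the same lemma there are no other sheets, and $T_{-1}$ is the film. We conclude that $S_T=\emptyset$ for all tangent flows at points over $\partial\K\setminus\Pop$.

For any tangent flow $T$ of $\hat\K$, let $Z_T$ be the set of $x$ such that $((x,y),-1)$ is wild for all $y$. This set is closed, and Corollary \ref{cor:wild} gives
\begin{equation}\label{eq:ZT}
\dim Z_T\le m-4=n-3 .
\end{equation}
Outside $Z_T$ the rescalings of $\Sigma_t$ converge smoothly at time $-1$. If $S_T=\emptyset$, the limit is modelled at each such point on the half-space, on $Q$ or on the wedge. So it has multiplicity one. This proves (3).

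By Proposition \ref{prop:product}, all points over $\Sing$ are wild. Suppose that a tangent flow $T$ at such a point has an $m$-dimensional spine. For $t<0$ its mass off the wall lies on parallel planes, and these must pass through the origin to be self-shrinking. So $T_{-1}$ is a half-space, a plane or the film. The half-space has density one, so it does not occur at a wild point. In the other two cases $S_T\ne\emptyset$, and the point lies over $\Pop$. Corollary \ref{cor:wild} now gives
\[
\dP\bigl((\Sing\setminus\Pop)\times\R\bigr)\le m-1,\qquad\dP(\Sing\times\R)\le m .
\]
Since $m=n+1$, this proves (1).

For almost every $t$, the wild slice of $\hat\K$ is $\Ha^m$-null. By the area bounds, the limit measure is then $\mu_t\times\mathcal L^1$. Apply \eqref{eq:evol} to $K^\eps_t$ and a test function $\phi(x,t)\zeta(y)$, and integrate in time. The term with $H^2$ is handled by Fatou's lemma on the tame set. The term linear in $\vec H$ converges, because $\vec H$ is bounded in $L^2$ and small neighbourhoods of the wild set carry little area. In the limit $\vec H\cdot e_y=0$. This gives \eqref{eq:brakke}.

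If $\Pop=\emptyset$, cover $\Sing\cap\{t_1\le t\le t_2\}$ by finitely many cylinders of radii $r_j$ with $\sum r_j^n$ arbitrarily small. There is a Lipschitz cutoff $\psi$, vanishing on these cylinders, with
\[
\iint(|D\psi|^2+|\partial_t\psi|)\,d|\mu_t|\,dt+\sup_t|\mu_t|(\{\psi<1\})\le C\sum r_j^n .
\]
Identity \eqref{eq:evol} holds for $\phi\psi$. Since $H\in L^2$, we may let $\sum r_j^n\to0$. This gives equality in \eqref{eq:brakke}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:time}]
By Proposition \ref{prop:limits}(4), the forward translates of $\hat\K$ converge to a static limit flow. Let $Z$ be the set of $x$ such that all points $(x,y)$ are wild for this flow. By Corollary \ref{cor:wild}, $\dim Z\le n-3$. Outside $Z$ the convergence is smooth, and the sheets are described after Lemma \ref{lem:cones}. This proves (1). For $n\le2$ the set $Z$ is empty, so the flow is regular at all large times.

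The time projection of a set with $\dP<2$ is Lebesgue null. It therefore remains to treat $\Pop$ when $n=2$. In this case $Z_T=\emptyset$ for every tangent flow, by \eqref{eq:ZT}. It follows that, for each $X=(x,t)\in\Pop$ and $\delta>0$, all points $(x',t')\in\Sing$ close enough to $X$ satisfy
\begin{equation}\label{eq:sard}
t-t'\le\delta|x-x'|^2 .
\end{equation}
Indeed, otherwise rescaling by $\sqrt{t-t'}$ would produce a point of some $Z_T$.

Taking $\delta=1$, we can write $\Pop$ as a countable union of sets $E$ on each of which $|t-t'|\le|x-x'|^2$. Now fix any $\delta>0$. By \eqref{eq:sard}, each $E$ is an increasing union of sets $E_j$ on which $|t-t'|\le\delta|x-x'|^2$ whenever $|x-x'|<1/j$. The wall is covered by $Cr^{-2}$ balls of radius $r$. So the time projection of $E_j$ has outer measure at most $C\delta$, with $C$ independent of $j$. The same bound holds for $E$. Letting $\delta\to0$ completes the proof.
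\end{proof}

\begin{thebibliography}{99}

\bibitem{Allard} W.~K. Allard. On the first variation of a varifold. \emph{Ann. of Math.}, 95:417--491, 1972.

\bibitem{Andrews} B.~Andrews. Noncollapsing in mean-convex mean curvature flow. \emph{Geom. Topol.}, 16:1413--1418, 2012.

\bibitem{BH} Y.~Bao and R.~Haslhofer. Free boundary flow through cylindrical singularities. arXiv:2606.17353, 2026.

\bibitem{Barles} G.~Barles. Nonlinear Neumann boundary conditions for quasilinear degenerate elliptic equations and applications. \emph{J. Differential Equations}, 154:191--224, 1999.

\bibitem{Bellettini} C.~Bellettini. Extensions of Schoen--Simon--Yau and Schoen--Simon theorems via iteration \`a la De Giorgi. \emph{Invent. Math.}, 2025.

\bibitem{BK} G.~Bellettini and S.~Y. Kholmatov. Minimizing movements for mean curvature flow of droplets with prescribed contact angle. \emph{J. Math. Pures Appl.}, 117:1--58, 2018.

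\bibitem{CEL} O.~Chodosh, N.~Edelen, and C.~Li. Improved regularity for minimizing capillary hypersurfaces. arXiv:2401.08028.

\bibitem{DEGL} L.~De~Masi, N.~Edelen, C.~Gasparetto, and C.~Li. Regularity of minimal surfaces with capillary boundary conditions. \emph{Comm. Pure Appl. Math.}, 78:2436--2502, 2025.

\bibitem{DPM} G.~De~Philippis and F.~Maggi. Regularity of free boundaries in anisotropic capillarity problems and the validity of Young's law. \emph{Arch. Ration. Mech. Anal.}, 216:473--568, 2015.

\bibitem{Edelen} N.~Edelen. The free-boundary Brakke flow. \emph{J. Reine Angew. Math.}, 758:95--137, 2020.

\bibitem{EHIZ} N.~Edelen, R.~Haslhofer, M.~N. Ivaki, and J.~J. Zhu. Mean convex mean curvature flow with free boundary. \emph{Comm. Pure Appl. Math.}, 75:767--817, 2022.

\bibitem{EJ} T.~Eto and J.~Jang. Convergence of a minimizing movement scheme for contact-angle mean curvature flow in a smooth bounded domain. arXiv:2607.00094, 2026.

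\bibitem{Freire} A.~Freire. Mean curvature motion of graphs with constant contact angle at a free boundary. \emph{Anal. PDE}, 3(4), 2010.

\bibitem{Giga} Y.~Giga. \emph{Surface Evolution Equations: A Level Set Approach}. Birkh\"auser, 2006.

\bibitem{HK} R.~Haslhofer and B.~Kleiner. Mean curvature flow of mean convex hypersurfaces. \emph{Comm. Pure Appl. Math.}, 70:511--546, 2017.

\bibitem{HL} S.~Hensel and T.~Laux. BV solutions for mean curvature flow with constant contact angle: Allen--Cahn approximation and weak-strong uniqueness. \emph{Indiana Univ. Math. J.}, 73:111--148, 2024.

\bibitem{Huisken} G.~Huisken. Asymptotic behavior for singularities of the mean curvature flow. \emph{J. Differential Geom.}, 31:285--299, 1990.

\bibitem{Ilmanen} T.~Ilmanen. Elliptic regularization and partial regularity for motion by mean curvature. \emph{Mem. Amer. Math. Soc.}, 108(520), 1994.

\bibitem{IS} H.~Ishii and M.-H. Sato. Nonlinear oblique derivative problems for singular degenerate parabolic equations on a general domain. \emph{Nonlinear Anal.}, 57:1077--1098, 2004.

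\bibitem{Korevaar} N.~J. Korevaar. Maximum principle gradient estimates for the capillary problem. \emph{Comm. Partial Differential Equations}, 13:1--31, 1988.

\bibitem{Lieb96} G.~M. Lieberman. \emph{Second Order Parabolic Differential Equations}. World Scientific, 1996.

\bibitem{Lieb13} G.~M. Lieberman. \emph{Oblique Derivative Problems for Elliptic Equations}. World Scientific, 2013.

\bibitem{MS} J.~Metzger and F.~Schulze. No mass drop for mean curvature flow of mean convex hypersurfaces. \emph{Duke Math. J.}, 142:283--312, 2008.

\bibitem{RS} A.~Ros and R.~Souam. On stability of capillary surfaces in a ball. \emph{Pacific J. Math.}, 178:345--361, 1997.

\bibitem{SS} R.~Schoen and L.~Simon. Regularity of stable minimal hypersurfaces. \emph{Comm. Pure Appl. Math.}, 34:741--797, 1981.

\bibitem{Tashiro} K.~Tashiro. Existence of weak mean curvature flow with prescribed contact angle via elliptic regularization. arXiv:2410.12283.

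\bibitem{WZ} G.~Wang and X.~Zhang. Regularity of stable capillary minimal hypersurfaces. arXiv:2605.20964, 2026.

\bibitem{W97} B.~White. Stratification of minimal surfaces, mean curvature flows, and harmonic maps. \emph{J. Reine Angew. Math.}, 488:1--35, 1997.

\bibitem{W00} B.~White. The size of the singular set in mean curvature flow of mean-convex sets. \emph{J. Amer. Math. Soc.}, 13:665--695, 2000.

\bibitem{W03} B.~White. The nature of singularities in mean curvature flow of mean-convex sets. \emph{J. Amer. Math. Soc.}, 16:123--138, 2003.

\bibitem{W05} B.~White. A local regularity theorem for mean curvature flow. \emph{Ann. of Math.}, 161:1487--1519, 2005.

\end{thebibliography}

\end{document}
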